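# Finite generation of symplectic cohomology and closed Reeb orbits for affine varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symplectic cohomology of every smooth complex affine variety is a finitely generated algebra over any field, and that its growth rate is its Krull dimension $d$. When $d\ge1$, every nondegenerate Reeb flow at infinity has at least $cT^d$ closed orbits of period at most $T$, for large $T$. When $d\geq 2$, every Reeb flow has infinitely many simple closed orbits. The proof counts holomorphic planes with one pole and needs no virtual techniques.

## 1. Introduction

Weinstein [W] conjectured that every Reeb flow on a closed contact manifold has a closed orbit. Viterbo [V1] proved this for hypersurfaces in $\mathbb R^{2n}$, and Taubes [T] proved it in dimension three. In higher dimensions, Acu [A] and Acu–Moreno [AM] treated iterated planar contact manifolds, extending the planar case [ACH]. Their method produces an orbit from a family of punctured rational curves, and it applies only to manifolds whose exact fillings are uniruled [MZ].

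Beyond the existence of one orbit lies the question of describing all the orbits that a contact structure forces. For the boundary of a Liouville domain, symplectic cohomology $SH^*$ records such orbits [V2, S2], whether or not rational curves are present. In this paper we determine its structure for all smooth complex affine varieties. These include $T^*S^n$ and the $A_k$ Milnor fibers, which are the basic examples in [A], as well as varieties containing no rational curves.

Let $X$ be a smooth connected affine variety of dimension $n\ge1$. Large spheres in $\mathbb C^N\supset X$ cut out its contact boundary $\partial X$. A contact form $\alpha$ on $\partial X$ defines filtered groups $SH^{<T}(X,\alpha)$, generated by the cohomology of $X$ and the closed orbits of period less than $T$.

**Main Theorem.** *Let $X$ be a smooth affine variety and $\mathbb K$ a field.*

1. *$SH^*(X;\mathbb K)$ is a finitely generated $\mathbb K$-algebra.*
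2. *Suppose it is nonzero, and let $d\le n$ be the Krull dimension of its even part. For every contact form $\alpha$ there are $c,C>0$ such that, for large $T$,*
$$cT^d\le \operatorname{rank}\big(SH^{<T}(X,\alpha)\to SH^*(X)\big)\le CT^d .$$
3. *For the weight filtration of Section 3.2 there is a constant $C'$ such that every class of weight $w$ which vanishes in $SH^*(X)$ already vanishes in weight $w+C'$.*

**Corollary.** *If $d\ge1$, every nondegenerate contact form on $\partial X$ has at least $c'T^d$ closed Reeb orbits of period at most $T$, for some $c'>0$ and all large $T$. If $d\ge2$, every contact form on $\partial X$ has infinitely many simple closed Reeb orbits.*

McLean [M1] showed that the growth rate is at most $n$. Ganatra and Pomerleano [GP2] constructed a multiplicative spectral sequence converging to $SH^*(X)$ from a normal crossings compactification $(\bar X,D)$. They deduced finite generation when $D$ contains no problematic rational curves, and when the reduced divisor $D$ is ample with connected strata. Pomerleano [P] proved finite generation for log Calabi–Yau varieties. For a general pair, sphere bubbles in $D$ obstruct these arguments. The Main Theorem has no hypothesis on the compactification. It does not settle the Weinstein conjecture for arbitrary contact manifolds.

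Our classes come from the log PSS moduli spaces of [GP1], and they act as local versions of Seidel's element [S1]. The new step is the compactification. We keep the complex structure integrable near the pole and allow the order of the pole to drop, as for Givental's quasimaps [Gv]. An adaptation of Drinfeld's proof [D] of the Grinberg–Kazhdan theorem [GK] then shows that such a drop has real codimension at least two.

### Plan of the paper

Section 2 recalls the Floer theory we use. Section 3 gives a normal form near $D$, defines the weight filtration, and studies discs with a pole. Section 4 constructs one class for each component of $D$, by proving compactness (Sections 4.2 and 4.3) and computing a leading coefficient (Section 4.4). It then shows that these classes act periodically and deduces the Main Theorem.

## 2. Background

### 2.1. Liouville manifolds

Let $(\widehat X,\lambda)$ be the completion of a Liouville domain, with $\omega=d\lambda$ and Liouville field $Z$. Its *end* is the symplectization of the boundary. A function $H$ on the end is *homogeneous* if $dH(Z)=H$. Positive homogeneous functions correspond to contact forms. With the convention $\iota_{X_H}\omega=-dH$, their Hamiltonian flows are the Reeb flows.

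An affine variety $X$ has a smooth projective compactification $(\bar X,J_0)$ such that $D=\bar X\setminus X=D_1\cup\dots\cup D_m$ has simple normal crossings and supports an ample divisor with positive coefficients. Choose real numbers $a_j>0$, *linearly independent over $\mathbb Q$*, for which $\sum a_jD_j$ is a Kähler class. For defining sections $s_j$ and suitable Hermitian metrics, put
$$\varphi=-\sum a_j\log\|s_j\|^2,\qquad \lambda_0=-\tfrac1{4\pi}\,d\varphi\circ J_0 .$$
Then $d\lambda_0$ extends to a Kähler form on $\bar X$. High sublevel sets of $\varphi$ are Liouville domains, whose deformation class is independent of all choices [S2, M1].

### 2.2. Floer homology

We refer to [V2, S2, R, CO] for the following facts. Fix a positive homogeneous function $r$. A Hamiltonian is *admissible* if it equals $\sigma(t)r-c(t)$ at infinity, with $\sigma\ge0$ and $\int\sigma>0$. The action is
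$$\mathcal A_K(x)=\int x^*\lambda-\int K\,dt .$$
For autonomous $K$, the action of an orbit is the average of $dK(Z)-K$ along it.

The differential counts solutions of $\partial_su+J(\partial_tu-X_K)=0$. Its output is at $s=-\infty$, and it lowers action. The $\mathbb Z/2$-graded group $HF^I(K)$ is defined, after a small perturbation, for intervals $I$ with $\sup I<\int c$ whose endpoints are not actions of orbits.

**(F1)** Subdividing $I$ gives an exact triangle. If $K\le K'$, there is a continuation map $HF^I(K)\to HF^I(K')$. Along a family of Hamiltonians for which the endpoints of $I$ are never actions, the groups are isomorphic, compatibly with continuation.

**(F2)** Let $H$ be homogeneous, and suppose $K=\sigma H-c$ near $\{H=\rho\}$. Suppose $J$ is of *contact type* there, meaning that $\lambda\circ J$ is a positive multiple of $dH$. Let $S$ be a compact piece of a Floer solution lying in $\{H\ge\rho\}$. By Stokes' theorem, its energy is
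$$\int_{\partial S}\big(u^*\lambda-(K+c)\,dt\big).$$
The part of $\partial S$ mapped to $\{H=\rho\}$ contributes nonpositively [AS, Lemma 7.2]. In particular, a cylinder with both ends in $\{H<\rho\}$ stays in $\{H\le\rho\}$.

**(F3)** Write $K*F$ for the concatenation of two Hamiltonians. There is a product
$$HF^I(K)\otimes HF^{<b}(F)\to HF^{I+b}(K*F),$$
compatible with (F1). We define it using the Hamiltonian connection on the pair of pants which carries $K$ and $F$ on two disjoint bands, each running from an input to the output. This connection is flat. The energy of a solution is therefore the sum of the input actions minus the output action.

### 2.3. Symplectic cohomology

For a compact set $\Omega\subset\widehat X$ containing a Liouville domain with completion $\widehat X$, put
$$SH^I(\Omega)=\varinjlim_{K<0\text{ on }\Omega}HF^I(K).$$
The product is associative and graded commutative, and $SH^*(X)=\varinjlim_b SH^{<b}(\Omega)$. Inclusions of such sets give restriction maps, and the Liouville flow rescales the action. Hence any two of the resulting filtrations of $SH^*(X)$ agree up to a bounded multiplicative change of $b$. The filtration of a contact form $\alpha$ is that of the domain which $\alpha$ bounds.

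## 3. Normal crossings compactifications

### 3.1. Commuting circle actions

Normal forms of the following kind appear in [S2, M1, FMZ]. We include a proof because we need the symplectic form to tame $J_0$.

**Lemma 3.1.** *The form $\lambda_0$ can be deformed to a form $\lambda$ on $X$, defining the same Liouville deformation class, with the following properties.*

1. *The form $\omega=d\lambda$ extends to a symplectic form on $\bar X$ taming $J_0$. The period of $\lambda$ on a small positive meridian of $D_j$ tends to $-a_j$.*
2. *Near $D_j$ there is a function $\mu_j$ with a nondegenerate maximum $a_j$ along $D_j$. It satisfies $d\mu_j(Z)=\mu_j$ and generates a circle action preserving $\lambda$. These actions commute. Near $\bigcap_{j\in I}D_j$, the resulting action of $T^I$ is free on the complement of $D$.*
3. *Each $D_j=\{\zeta=0\}$ passes through a holomorphic chart $B_j=\{|\zeta|,|y|<\varrho\}\subset\mathbb C\times\mathbb C^{n-1}$, disjoint from the other components, in which*
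$$\mu_j=a_j-\pi|\zeta|^2,\qquad \lambda=\lambda_y-\frac{\mu_j}{2\pi}\,d\arg\zeta .$$
*Here $\lambda_y$ is the radial primitive of the standard form on $\mathbb C^{n-1}$.*

*Proof.* Near a general point of $D_j$, choose coordinates in which $\varphi+a_j\log|\zeta|^2$ equals $\pi(|\zeta|^2+|y|^2)$ up to a constant and cubic terms. Cutting off the cubic terms on a small ball gives the formula in (3) for $\lambda_0$.

By patching in normal crossings charts, choose a torsion-free connection for which all $D_j$ are totally geodesic. Choose also a Hermitian cometric for which their conormal bundles are mutually orthogonal. Take both to be flat on the $B_j$. Both conditions are convex and are preserved by diffeomorphisms preserving each $D_j$.

We construct the actions inductively, so that each preserves the connection, the metric and the primitive near its divisor. Define the $j$-th action $\rho_\tau$ by rotating the normal bundle of $D_j$ clockwise in exponential coordinates. It preserves the other components. It commutes with the earlier actions, because they preserve the data defining it.

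Let $\chi$ be a logarithmic cutoff function of the normal distance, equal to $1$ near $D_j$. Use $\chi$ to interpolate from the connection and the cometric to their averages. With $V$ the generator of $\rho_\tau$, put
$$\beta=\int_0^1(\tfrac12-\tau)\,\rho_\tau^*\iota_V\omega\,d\tau,\qquad \kappa=\int_0^1(\tfrac12-\tau)\,\rho_\tau^*\lambda(V)\,d\tau ,$$
and replace $\lambda$ by $\lambda+\chi\beta+d(\chi\kappa)$. Integration by parts shows that $\lambda+\beta+d\kappa$ is the average of $\lambda$. The new symplectic form is
$$(1-\chi)\,\omega+\chi\,\omega_{\rm av}+d\chi\wedge\beta .$$

The form $\beta$ is smooth on a neighborhood of $D_j$ in $\bar X$ and vanishes along $D_j$, so the last term can be made arbitrarily small. If all cutoffs have thin support, the metric stays $\varepsilon$-close to the original one. Then $d\rho_\tau$ is $O(\varepsilon)$-close to a unitary map, and taming persists with uniform constants. Invariance under the earlier actions persists near their divisors. The form $\lambda$ is unchanged on a slightly smaller $B_j$. Now $\mu_j=\lambda(V)$ has the properties in (2).

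It remains to compare deformation classes. We have $\lambda=\lambda_1+d\kappa'$, where $\lambda_1-\lambda_0$ is smooth on $\bar X$. Let $\varphi'$ be the sum of the functions $-a_j\log(a_j-\mu_j)$, each cut off monotonically away from $D_j$. Near $D$ we have $|d\varphi|\to\infty$ and $|d\varphi'-d\varphi|\le C\varepsilon|d\varphi|$.

By taming, the Liouville fields $Z_s$ of the forms between $\lambda_0$ and $\lambda_1$ satisfy $d\varphi(Z_s)\ge c|d\varphi|^2$ and $|Z_s|\le C|d\varphi|$ near $D$. For small $\varepsilon$ they therefore increase $\varphi'$ near $D$. So does $Z$, by (2), and hence so do the Liouville fields of the forms between $\lambda_1$ and $\lambda$. A high sublevel set of $\varphi'$ is thus a Liouville domain throughout. $\square$

### 3.2. The weight filtration

Put $\nu_j=\mu_j/a_j$ and $h=\max_j\nu_j$ near $D$. The function $h$ extends homogeneously over the end of $\widehat X$. Setting $h=0$ on the core, we have $X=\{h<1\}$. For some $\delta_0>0$, each $\nu_j$ and its circle action extend to the cone $\{\nu_j>(1-\delta_0)h\}$. Elsewhere we set $\nu_j=h/2$, a value that will never matter.

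For small $\delta$, let $t_1,\dots,t_m$ be independent random variables of mean $1$ with smooth densities supported in $[1-\delta^2,1+\delta^2]$. Put
$$M_\delta(\nu)=\mathbb E\big[\max_j t_j\nu_j\big].$$
This function is smooth and homogeneous, and it lies between $\max\nu$ and $(1+\delta^2)\max\nu$. Its partial derivatives lie in $[0,1+\delta^2]$. The $j$-th one vanishes where $\nu_j<(1-2\delta^2)\max\nu$. Where all but the $j$-th vanish, $M_\delta=\nu_j$. We take $r$ to be one fixed function $M_\delta(\nu)$.

A Hamiltonian equal to $\sigma H-c$ for large $H$ can be *made admissible* by adding $\chi(H)(Cr-\sigma H)$. Here $C$ is large and $\chi$ increases from $0$ to $1$. On the modified region, $dK(Z)-K\ge c$. All the autonomous Hamiltonians built in this way below are locally functions of the $\mu_j$, so they Poisson commute.

Let $\Omega=\{h\le1\}$. A *weight* is a number $a\cdot v$ with $v\in\mathbb Z_{\ge0}^m$. The weights form a discrete set, and each determines its vector $v$.

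**Definition 3.2.** An autonomous admissible Hamiltonian $K$ is *$(\eta,b)$-adapted* if the following hold.

1. $K$ is constant on $\{h\le1-\eta\}$, and $-\eta\le K<0$ on $\Omega$.
2. On $\{|h-1|\le\eta\}$, it is locally a nondecreasing function of those $\mu_j$ with $\nu_j>(1-\eta)h$. It is also a convex function of $h$ on each Liouville trajectory there.
3. $dK(Z)-K>b$ on $\{h\ge1+\eta\}$.

An orbit of such a $K$ with action less than $b$ has a *winding vector* $v=\partial K/\partial\mu\in\mathbb Z^m_{\geq0}$, and its action is $v\cdot\mu-K$. By convexity, $K\le3\eta\,v\cdot\mu$ along it. Hence
$$|\mathcal A_K-a\cdot v|\le C\eta\,(1+a\cdot v).\tag{3.1}$$

**Lemma 3.3.** *Suppose $\sup I<b-1$ and the endpoints of $I$ are not weights. For small $\eta$, the map $HF^I(K)\to SH^I(\Omega)$ is an isomorphism for every $(\eta,b)$-adapted $K$.*

*Proof.* The adapted Hamiltonians form a convex set. They are cofinal, as one sees by taking steep convex functions of $M_\delta(\nu)$ and making them admissible. Now apply (3.1) and (F1). $\square$

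For a weight $w=a\cdot v$ and small $\varepsilon$, put
$$V_w=SH^{<w+\varepsilon}(\Omega),\qquad L_v=SH^{(w-\varepsilon,w+\varepsilon)}(\Omega).$$
These spaces are finite-dimensional. If $w^-$ is the preceding weight, then $V_{w^-}\to V_w\to L_v$ is exact. Moreover, $L_v=0$ if $v$ has more than $n$ nonzero entries. We call the system $(V_w)$ the *weight filtration*.

### 3.3. Discs with a pole

Embed $X\subset\mathbb C^N$ by a very ample divisor $\sum k_jD_j$ with all $k_j>0$, and put $l=N-n$. The Banach algebra $\mathbf H=W^{3/2,2}(S^1,\mathbb C)$ splits as $\mathbf H_+\oplus\mathbf H_-$, where $\mathbf H_+$ consists of the functions extending holomorphically over the unit disc. Let $\mathcal L\subset\mathbf H^N$ be the complex manifold of loops in $X$. Fix $k\ge1$, and put
$$\mathcal V=z^{-k}\mathbf H_+^N,\qquad \mathcal Z=\mathcal L\cap\mathcal V .$$
Thus $\mathcal Z$ is the space of holomorphic discs in $X$ with a pole of order at most $k$ at $0$. Let $\ell:\mathcal V\to\mathbb C^N$ be the coefficient of $z^{-k}$.

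The space $\mathcal Z$ is singular and has infinite codimension in $\mathcal V$. The next lemma gives it a dimension theory.

**Lemma 3.4.** *Let $u_0\in\mathcal Z$ be real analytic. There is a biholomorphism $\Psi$ from a neighborhood of $u_0$ in $\mathbf H^N$ onto a neighborhood of $(u_0,0)$ in $\mathcal L\times\mathbf H^l$, given pointwise on $S^1$, such that $\Psi^{-1}(\mathcal Z\times\mathbf H_+^l)\subset\mathcal V$.*

*Say that a complex submanifold $Y\subset\mathcal Z$ has codimension $c$ if $\Psi^{-1}(Y\times\mathbf H^l_+)$ has complex codimension $c$ in $\mathcal V$. Near $u_0$, the manifold points of $\mathcal Z\cap\{\ell\neq0\}$ form finitely many submanifolds $\mathcal Z^c$ of finite codimensions $c$. The set $\overline{\mathcal Z^c}\cap\{\ell=0\}$ is a countable union of submanifolds of finite codimension greater than $c$.*

*Proof.* Choose generic linear coordinates $x=(x',x'')\in\mathbb C^n\times\mathbb C^l$. Let $f=(f_1,\dots,f_l)$ be generic linear combinations of generators of the ideal of $X$. Put $Q=\partial f/\partial x''$ and $\Delta=\det Q$. At each point of $X$, the vanishing of $\Delta$ is a complex codimension one condition on these choices. We may therefore assume that $\Delta\ne0$ along $u_0(S^1)$.

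For a loop $y$ near $u_0$, let $\pi(y)$ be the nearby loop in $X$ with the same $x'$-coordinates. For a large integer $M$, define
$$\Psi(y)=\big(\pi(y),\;z^{-M}\Delta(y)^{-2}f(y)\big).$$
We claim that, near $u_0$,
$$\mathcal C:=\Psi^{-1}(\mathcal Z\times\mathbf H_+^l)=\{y\in\mathcal V:\ z^{-M}\Delta(y)^{-2}f(y)\in\mathbf H_+^l\}.\tag{3.2}$$

Write $x[\xi]=x+(0,\,z^M\Delta(x)\operatorname{adj}Q(x)\,\xi)$. Taylor's formula gives
$$f(x[\xi])=f(x)+z^M\Delta(x)^2(\xi+z^MR),\qquad \Delta(x[\xi])=\Delta(x)(1+z^MS).$$
Here $R=O(|\xi|^2)$ and $S=O(|\xi|)$ are polynomials in $(z,x,\xi)$, whose degrees in $x$ do not depend on $M$. Take $M$ so large that $z^MR$, $z^MS$ and $x[\xi]-x$ have no pole when $x\in\mathcal V$ and $\xi\in\mathbf H^l_+$.

Suppose $y$ lies in the right side of (3.2) and $\Psi(y)=(u,g)$. The implicit function theorem solves $\xi+z^MR=-g$ in $\mathbf H^l_+$, and then $u=y[\xi]\in\mathcal V$. Conversely, given $u\in\mathcal Z$ and a small $g\in\mathbf H_+^l$, solve $\xi+z^MR=(1+z^MS)^2g$ with $x=u$. Then $y=u[\xi]\in\mathcal V$ has $\Psi(y)=(u,g)$. This proves (3.2), and also shows that $\ell(y)=\ell(\pi(y))$ on $\mathcal C$.

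Choose $E$ so that $z^E\Delta(y)$ and $z^Ef(y)$ are polynomials in $z$ and $z^ky$. Let $P(y)$ be the monic polynomial whose roots are the zeros of $z^{M+2E}\Delta(y)^2$ in the disc. It has constant degree, depends holomorphically on $y$, and vanishes at $0$. Through the graph of $y\mapsto P(y)$, the set $\mathcal C$ is identified with the set of pairs $(y,P)$ near $(u_0,P(u_0))$ such that
$$P\ \text{ divides both }\ z^{M+2E}\Delta(y)^2\ \text{ and }\ z^{2E}f(y).$$

Divide with remainder: $z^ky=Py_1+y_2$, where $y_1\in\mathbf H_+^N$ and $\deg y_2<\deg P$. Then $(y_1,y_2,P)$ are holomorphic coordinates. The divisibility conditions are polynomial equations in $(y_2,P)$ alone, and $\ell=y_2(0)$ on $\mathcal C$. So $\mathcal C$ is locally a product $\mathcal S\times\mathbf H_+^N$, where $\mathcal S$ is a finite-dimensional analytic set and $\ell$ is a function on $\mathcal S$.

An irreducible component of $\mathcal S$ not contained in $\{\ell=0\}$ meets that set in smaller dimension. Take the union of all such components of a given dimension, intersect it with $\{\ell=0\}$, and stratify by iterated singular loci. The corresponding strata in $\mathcal C$ are intrinsically defined. They are thus invariant under translation in the factor $\mathbf H^l_+$ of (3.2), and have the form $\Psi^{-1}(Y\times\mathbf H_+^l)$. $\square$

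## 4. Proof of the Main Theorem

### 4.1. Setup

Fix an index $i$. From here through Section 4.4 we write $a$ for the number $a_i$, and $\mathbf a$ for the vector of all the $a_j$. Choose $\sigma\in(0,1)$ such that $|\mathbf a\cdot v/a-1|\ge2\sigma$ for all $v\ne e_i$. For $\delta\ll\sigma,\delta_0$, put
$$H=a\,M_\delta\big((1-2\delta)\nu_1,\dots,\nu_i,\dots,(1-2\delta)\nu_m\big),$$
where only the $i$-th entry is unscaled. Then
$$(1-2\delta)\,a h\le H\le(1+\delta^2)\,ah .$$

We have $H=\mu_i$ on the cone $\mathcal U=\{\nu_i>(1-\delta)h\}$. This cone is connected, since it is swept out under the Liouville flow by a tubular neighborhood of $D_i$ with $D$ removed. By Euler's identity, a closed orbit of $H$ with winding vector $v$ has period $(1+O(\delta))\,\mathbf a\cdot v/a$. The period is exactly $1$ when $v=e_i$. So $H$ has no periods in $(1,1+\sigma]$.

For $R\in[a(1-5\delta),2a]$, choose a convex function $g(\rho)$, varying smoothly with $R$, such that:

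- $g$ is constant for $\rho\le a(1-7\delta)$;
- $g(\rho)=\rho$ for $a(1-6\delta)\le\rho\le R$;
- $g$ has slope $1+\sigma$ for $\rho\ge R+a\delta/2$.

Let $F=g(H)$, made admissible in the region $H\ge3a$. Every orbit of $F$ has action either at most $0$ or at least $2A_0$, where $A_0=\sigma a/4$. On the connected open set
$$\mathcal P=\{x\in\mathcal U:\ a(1-6\delta)<\mu_i(x)<R\},$$
the flow of $F$ is the $i$-th circle action, and its orbits there have action $0$.

A *bump* at $p\in\mathcal P$ is a function $b\ge0$ supported in a Darboux ball in $\mathcal P$ centered at $p$. We require it to be radial, to equal $1-|\cdot|^2$ near $p$, and to have no other critical point in $\{b>0\}$. For small $\epsilon>0$, put
$$F_p=F+\epsilon\,\big(1-b\circ\phi_F^{-t}\big).$$
The flow of $F_p$ is $\phi_F^t\circ\phi^t_{-\epsilon b}$. The orbit $\gamma_p$ through $p$ is nondegenerate, of even degree, and has action $0$. Every other orbit has action at most $-\epsilon$ or greater than $A_0$. By (F1), continuation identifies $HF^{<A_0}(F)$ with $HF^{<A_0}(F_p)$.

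**Proposition 4.1.** *Let $R=2a$ and let $\delta$ be small. There is an even class $\theta\in HF^{<A_0}(F)$ with the following property. Every $p\in\mathcal P$ has a bump such that, for all small $\epsilon$, the class $\theta$ is represented in the complex of $F_p$ by a nonzero multiple of $\gamma_p$ plus orbits of action below $-\epsilon/2$.*

We first reduce to a single choice of data. Consider the subspace
$$\operatorname{im}\big(HF^{<-\epsilon/2}(F_p)\to HF^{<A_0}(F_p)\big)\subset HF^{<A_0}(F).\tag{4.1}$$
By (F1), it does not change when $\epsilon$ shrinks, or when the bump is moved by a Hamiltonian isotopy supported in $\mathcal P$. Such isotopies act transitively on $\mathcal P$. Whether the subspace is proper is also independent of $R$. It therefore suffices to find a cycle containing $\gamma_p$ for one choice of $R$ and $p$.

We take $R=a(1-5\delta)$. We let $p=(\zeta_0,0)\in B_i$ be a point with $\mu_i(p)=a(1-\frac{11}2\delta)$, and use a bump that is radial in the coordinates of $B_i$.

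### 4.2. Planes with a pole

Let $W=\{H\le a(1-4\delta)\}$, a compact subset of $X$. Let $f$ equal $F_p-\min F$ near $W$. Extend $f$ over $\bar X$ as a nondecreasing function of $H$ which is constant near $D$. Then $f\ge0$. Near $\partial W$ we have $f=(1+\sigma)H-c$, where
$$c\ge\sigma a(1-5\delta)+a(1-7\delta)-\epsilon>a .$$

Choose $\omega$-tame almost complex structures $J_{s,t}$ on $\bar X$ which equal $J_0$ for $s\ge-1$, and equal $J_0$ near $D$ for all $s$. For $s\le-2$, we require them to be independent of $s$, compatible near the orbits in $W$, and of contact type near $\partial W$. By (F2), the complex $CF^{<A_0}(F_p)$ is computed by the orbits and cylinders of $f$ inside $W$.

Let $\beta(s)$ decrease from $1$ for $s\le-2$ to $0$ for $s\ge-1$, and put $z=e^{-2\pi(s+it)}$. For an orbit $x\subset W$, let $\mathcal M(x)$ be the space of maps $u:\mathbb R\times S^1\to X$ satisfying
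$$\partial_su+J(\partial_tu-\beta X_f)=0,\qquad \lim_{s\to-\infty}u=x,\tag{4.2}$$
and extending over $z=0$ to a map that meets $D$ transversally at a point of $D_i\setminus\bigcup_{j\ne i}D_j$. Put $k=k_i$. Then the restriction of $u$ to $|z|=1$ lies in $\mathcal Z\cap\{\ell\neq0\}$.

**Lemma 4.2.** *There are constants $S$ and $C$ such that every $u\in\mathcal M(x)$ has energy at most $a-\mathcal A_f(x)$ and satisfies:*

1. *some loop $u(s_0,\cdot)$ with $-S<s_0<-2$ lies in the interior of $W$, and $u(s,\cdot)\subset W$ for $s\le s_0$;*
2. *$|u|\le C|z|^{-k}$ for $s\ge-S$.*

*Proof.* The function $\mathcal A_{\beta(s)f}(u(s,\cdot))$ has derivative $\int|\partial_su|^2dt-\beta'\int f\,dt\ge0$, and it tends to $a$ as $s\to\infty$. This gives the energy bound.

Suppose a loop $u(s_1,\cdot)$ with $s_1\le-2$ misses $W$. Apply (F2) to the part of $\{s\le s_1\}$ mapped outside $W$. We obtain $\mathcal A_f(u(s_1,\cdot))\ge c>a$, which is impossible. So all these loops meet $W$.

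For $S$ large, the energy bound yields $s_0\in(-S,-2)$ at which $\|\partial_tu-X_f\|_{L^2}$ is small. That loop is uniformly close to an orbit of $f$ meeting $W$, and all such orbits lie in the interior of $W$. Now (F2) gives (1).

Near $D$ the map $u$ is $J_0$-holomorphic. For a large constant $C_1$, the function
$$\max(\log|u|,C_1)+k\log|z|$$
is therefore subharmonic. It is bounded above near $z=0$, so the maximum principle gives (2). $\square$

### 4.3. Regularity and compactness

Perturb $f$ in the interior of $W$, away from $\gamma_p$, so that its orbits in $W$ are nondegenerate. Choose $J$ generic for the Floer complex. Finally, add to (4.2) a small generic Hamiltonian term supported in $(-S,-2)\times S^1\times\operatorname{int}W$. The proof of Lemma 4.2 is unaffected, up to a small error in the energy bound.

**Lemma 4.3.** *The spaces $\mathcal M(x)$ are regular. Their components of dimension $0$ are finite, and those of dimension $1$ are compact up to breaking off one Floer cylinder in $W$.*

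*Proof.* Cover the real analytic loops in $\mathcal Z$ by countably many charts from Lemma 3.4. Let $Y$ be one of the countably many submanifolds given by that lemma, of codimension $c$. Consider solutions of (4.2) on $\{s\le0\}$ whose boundary loop lies in $Y$.

Adjoin an unknown $g\in\mathbf H_-^l$ and impose the condition
$$\Psi^{-1}(u|_{s=0},\,g)\in\Psi^{-1}(Y\times\mathbf H^l_+).$$
This forces $g=0$, so it changes neither the solutions nor the kernel and cokernel of the linearization.

If the right side is replaced by $\mathcal V$, the linearization is a Cauchy–Riemann operator. Its bundle is obtained by gluing $u^*TX\oplus\mathbb C^l$, by means of $d\Psi$, to a holomorphic bundle over the disc. It is Fredholm, and its index $\iota(u)$ is locally constant and additive under gluing of Floer cylinders. Hence the problem with boundary condition $Y$ is Fredholm of index $\iota(u)-2c$.

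Consider the solutions satisfying Lemma 4.2(1). They pass through the support of the allowed perturbations. An element of the cokernel of the universal linearization vanishes on an open set, hence everywhere by unique continuation. Its boundary component then vanishes too, because variations of $u$ have arbitrary boundary values. By the Sard–Smale theorem, all these problems are regular for a generic perturbation.

The discs meeting $D$ as in the definition of $\mathcal M(x)$ form a manifold, which is open in $\mathcal Z$. It is therefore locally an open subset of some $\mathcal Z^c$. So $\mathcal M(x)$ is regular.

Now let $u_\nu\in\mathcal M(x)$ have index at most $1$. By Lemma 4.2, the maps $u_\nu$ stay in compact subsets of the exact manifold $X$ away from $z=0$, so no spheres bubble there. A subsequence converges on compact subsets of the cylinder to a solution $u_0$, possibly together with broken Floer cylinders in $W$. Moreover, $z^ku_\nu\to z^ku_0$ uniformly near $z=0$. Passing to a further subsequence, the boundary loops of the $u_\nu$ lie in a single $\mathcal Z^c$ in a chart around $u_0$. Then
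$$\iota(u_0)-2c\le\iota(u_\nu)-2c\le1 .$$

If $\ell(u_0)=0$, Lemma 3.4 puts the boundary loop of $u_0$ in some $Y$ of codimension at least $c+1$. Then $u_0$ solves a regular problem of index at most $-1$, which is impossible.

So $\ell(u_0)\ne0$. The maps $u_\nu$ then converge in $\bar X\subset\mathbb P^N$ across $z=0$, and their intersection numbers with the $D_j$ pass to the limit. Thus $u_0\in\mathcal M(x')$ for some orbit $x'$. Additivity of the index finishes the proof. $\square$

Orient these spaces in the usual way, as in [GP1]. By Lemma 4.3 and Floer gluing, the count of their isolated points
$$\Theta=\sum_x\#\mathcal M(x)\cdot x$$
is a cycle in $CF^{<A_0}(F_p)$.

### 4.4. The leading coefficient

**Lemma 4.4.** *For small $\delta$ and suitable $J$, the coefficient of $\gamma_p$ in $\Theta$ is $\pm1$.*

*Proof.* We first use the unperturbed Hamiltonian $f$. On $B_i$ take $J=L\,J_0\,L^{-1}$, where
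$$L(\dot\zeta,\dot y)=\Big(\dot\zeta+\tau\,\frac{2\pi\lambda_y(\dot y)}{\mu_i}\,i\zeta,\ \dot y\Big).$$
Here $\tau(s,|\zeta|)\in[0,1]$ is a cutoff supported near $\partial W$ and in $s<-1$, and equal to $1$ near $\partial W$ for $s\le-2$. Where $\tau=1$, the structure $J$ is of contact type. It is tame for small $\delta$, it is standard along $y=0$, and the projection to $y$ is holomorphic.

*Confinement.* A solution $u\in\mathcal M(\gamma_p)$ has energy at most $a-\min F\le7\delta a$. In $B_i$ it is $J_0$-holomorphic where $|\zeta|\ge\varrho/8$, and its $y$-component is holomorphic where $|y|\ge\varrho/8$. For small $\delta$, the monotonicity lemma applied to $u$ shows that $u$ avoids
$$\{\varrho/4\le|\zeta|\le3\varrho/4,\ |y|\le3\varrho/4\}.$$
The same lemma applied to the $y$-component then shows that $u$ cannot reach $|y|=\varrho/2$ from $\gamma_p$. So $u$ stays in $B_i$.

*A winding argument.* Suppose a complex function $\psi$ on the cylinder solves a real linear Cauchy–Riemann equation with the following behavior at the ends:

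- for $s\ll0$, it decays and solves $\partial_s\psi+i\partial_t\psi+2\epsilon\psi=0$;
- for $s\gg0$, it contains only the Fourier modes $e^{2\pi iqt}$ with $q\le0$, and has a leading mode unless it vanishes.

If $\psi\not\equiv0$, its winding number is at least $1$ at $-\infty$ and at most $0$ at $+\infty$. This contradicts the positivity of its zeros. So $\psi\equiv0$. The corresponding operator has index zero, since the two sets of modes are complementary.

*The unique solution.* The bump is radial, so each component of $y$ solves such an equation. Hence $y\equiv0$. In the rotating coordinate $\hat\zeta=e^{2\pi it}\zeta$, the Hamiltonian $f$ is autonomous, and (4.2) becomes
$$\partial_s\hat\zeta+i\partial_t\hat\zeta+\nabla(\beta f-\mu_i)(\hat\zeta)=0 .$$

One solution is independent of $t$. It equals $\zeta_0$ for $s\le-2$ and follows this gradient flow afterwards. It never reaches the rest point $0$, and it equals $Ce^{-2\pi s}$ with $C\neq0$ for $s\ge-1$. So it belongs to $\mathcal M(\gamma_p)$. The winding argument, applied to the difference of two solutions, shows that it is unique. Applied to the linearized operator, which is triangular, it shows that the solution is regular of index zero.

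*Perturbation.* Let the perturbations of Section 4.3 tend to zero. Solutions asymptotic to $\gamma_p$ cannot break, because all other orbits in $W$ have smaller action. A limit with contact orders $v$ at $z=0$ satisfies
$$a(1-7\delta)\le\mathbf a\cdot v\le a ,$$
which forces $v=e_i$. So these solutions converge to the regular solution above. For small perturbations there is therefore exactly one. $\square$

*Proof of Proposition 4.1.* The orbit $\gamma_p$ is the only generator of $CF^{<A_0}(F_p)$ with action above $-\epsilon/2$. By Lemma 4.4, the even part of $\Theta$ represents a class outside the subspace (4.1). By the reduction in Section 4.1, this subspace is proper in even degree for $R=2a$ as well. Choose $\theta$ outside it. $\square$

### 4.5. Periodicity

We return to writing $a=(a_1,\dots,a_m)$.

**Proposition 4.5.** *Let $v_i\ge1$. There is an even class in $V_{a_i}$ such that multiplication by it is an isomorphism $L_v\to L_{v+e_i}$.*

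*Proof.* Let $I$ be a short interval around $a\cdot v$, so that $I$ and $I+2a_i\delta+a_i$ each contain a single weight for all small $\delta$. Fix $b>a\cdot v+a_i+2$, and choose parameters $\delta'\ll\delta\ll\eta\ll1$.

Let $F$ and $\theta$ be as in Proposition 4.1, and put $F^\flat=F-a_i(1+\delta)$. Then $F^\flat<0$ on $\Omega$. Since $F$ has no actions in $(0,A_0]$, the class $\theta$ lives at arbitrarily small positive action. It therefore defines a class in $V_{a_i}$.

Let $K$ be an $(\eta,b)$-adapted Hamiltonian with $K\ge-\eta/2$ which, on $\{h\le2\}$, is a convex function of $M_{\delta'}(\nu)$ that is constant on $\Omega$. Then $K+F^\flat$ is also $(\eta,b)$-adapted. As $K$ and $F^\flat$ commute, reparametrizing time deforms $K*F^\flat$ to $K+F^\flat$ without changing actions. By Lemma 3.3, the multiplication in question is the map
$$\cdot\,\theta:\ HF^I(K)\to HF^I(K*F).\tag{4.3}$$

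*The generators correspond.* By (3.1), orbits of $K$ with action in $I$ have winding vector $v$. Orbits of $K+F$ with action in $I$ have winding vector $v+e_i$, and along them $\partial F/\partial\mu_i\le1+\delta^2<v_i+1$. In both cases $\partial K/\partial\mu_i>0$. This implies that $\nu_i\ge(1-2\delta'^2)h$ and $1\le h\le1+\eta$, so all these orbits lie in $\mathcal P$.

On $\mathcal P$ the time-one map of $F$ is the identity and its orbits have action zero. Perturb $K$ near its orbits so that those with action in $I$ become nondegenerate and have distinct actions. The generators on the two sides of (4.3) then correspond bijectively, with equal actions. By the five lemma, it suffices to prove that (4.3) is nonzero on a narrow window containing a single generator $x$.

*The diagonal coefficient.* Let $p=x(0)$. For small $\epsilon$, replacing $F$ by $F_p$ does not change the target group in this window. Its generator is the concatenation $x*\gamma_p$. By Proposition 4.1, $\theta$ is a nonzero multiple of $\gamma_p$ plus terms of negative action. By (F3), those terms cannot contribute to $x*\gamma_p$.

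A solution with inputs $x,\gamma_p$ and output $x*\gamma_p$ has zero energy, so it is the flat section through $p$. Its linearized operator is injective, by the linearized energy identity. To compute the index, trivialize along $\gamma_p$ by the circle action. Then $\gamma_p$ becomes the nondegenerate minimum of a $C^2$-small Hamiltonian, which has the degree of the unit. For small $\epsilon$, the orbit $x*\gamma_p$ has the degree of $x$. So the index is zero and the solution is regular, as for the constant solutions in [G]. Its contribution is $\pm1$, which proves the proposition. $\square$

### 4.6. Proof of the Main Theorem

All our groups commute with field extension. Finite generation descends from an extension field, and ranks and Krull dimension are unchanged. So we may assume that $\mathbb K$ is uncountable.

Fix $i$. For each $v$ with $v_i\ge1$, the even classes in $V_{a_i}$ that induce an isomorphism $L_v\to L_{v+e_i}$ form a Zariski open set. It is nonempty by Proposition 4.5. There are countably many $v$, so one class $\theta_i$ lies in all these sets.

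The space $L=\bigoplus_vL_v$ is a $\mathbb Z^m$-graded module over $\mathcal R=\mathbb K[\theta_1,\dots,\theta_m]$. By the choice of the $\theta_i$, it is generated by the finite-dimensional spaces $L_v$ with $v\in\{0,1\}^m$. Hence it is Noetherian.

*Part (1).* The images of the maps $V_{a\cdot v}\to L_v$ form a graded submodule of $L$. Lift finitely many homogeneous generators of it to classes $y_j\in V_{w_j}$. Since $V_{w^-}\to V_w\to L_v$ is exact, induction on $w$ shows that $V_w$ is spanned by the images of the products
$$\theta^u y_j\qquad\text{with}\qquad a\cdot u+w_j\le w.\tag{4.4}$$
So $SH^*(X)$ is a finitely generated $\mathcal R$-module, and in particular a finitely generated algebra.

*Part (2).* By (4.4), the weight filtration on $SH^*(X)$ is the filtration of a finitely generated $\mathcal R$-module by weighted degree. Its dimension in weights at most $T$ is therefore comparable to $T^d$, where $d$ is the dimension of the support of this module. The even part of $SH^*(X)$ is finite over the image of $\mathcal R$, so $d$ is its Krull dimension.

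The dimensions of the $L_v$ are bounded, and $L_v=0$ when $v$ has more than $n$ nonzero entries. So $d\le n$. By Section 2.3, the same bounds on the rank hold for the filtration of any contact form.

*Part (3).* Apply the argument of part (1) to the kernels of the maps $V_w\to SH^*(X)$. Their images in $L$ also form a graded submodule. So each kernel is spanned by products as in (4.4), for finitely many classes $y_j$ that vanish in $SH^*(X)$. Choose $C'$ so that each $y_j$ vanishes in weight $w_j+C'$. Then $\theta^uy_j$ vanishes in weight $a\cdot u+w_j+C'\le w+C'$. $\square$

*Proof of the Corollary.* For a nondegenerate form, $SH^{<T}(X,\alpha)$ is computed by a complex with a fixed number of constant generators and two generators for each closed orbit of period less than $T$. Part (2) gives the first statement.

If there are finitely many simple closed orbits, the local Floer homology of their iterates has bounded dimension [GG, M2]. Then $\dim SH^{<T}(X,\alpha)=O(T)$, so $d\le1$. $\square$

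**Example 4.6.** Let $Q$ be the three-dimensional Heisenberg nilmanifold. Over $\mathbb F_2$, the ring $SH^*(T^*Q)$ is the loop homology of $Q$ [Ab], and it lies in degrees $0$ to $3$. Its degree zero part is carried by central classes, which vanish in $H_1(Q;\mathbb Q)$. If the ring were finitely generated, it would be a finite module over its degree zero part, and only finitely many classes of $H_1(Q;\mathbb Q)$ would occur. But every free homotopy class contributes. So $T^*Q$ is not Liouville isomorphic to an affine variety, although its symplectic cohomology grows polynomially.
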